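\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Hall}{\mathcal{H}}
\newcommand{\Sph}{\mathcal{H}^{\mathrm{sph}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title[MCSs, skein algebras, and Hall algebras]{Morse Complex Sequences, HOMFLY-PT Skein Algebras, and Hall Algebras of Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

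\begin{abstract}
Let $\Sigma$ be a compact oriented surface with non-empty boundary. Work of Morton and Samuelson on the torus led to the prediction that the HOMFLY-PT skein algebra of $\Sigma$ is a Hall algebra of the Fukaya category of $\Sigma$. We prove that the skein algebra is isomorphic to the spherical Hall algebra of the $\Z/2\Z$-graded Fukaya category, with the framing variable $a$ adjoined as a scalar. The isomorphism takes a Legendrian link in $\Sigma\times I$ to a polynomial in $a$ whose constant term counts its Morse complex sequences. It follows that the skein algebra does not depend on $a$, and that the spherical Hall algebra surjects onto the quantized $\GL_N$ character variety of $\Sigma$ for every $N$. A further corollary extends Rutherford's theorem on the Thurston-Bennequin number to $\Sigma\times I$.
\end{abstract}

\maketitle

\section{Introduction}

A Morse complex sequence, or MCS, records the chain complexes that a generating family would place along the front of a Legendrian link. MCSs were introduced by Pushkar and developed by Henry \cite{He}. For knots in $\R^3$, Henry and Rutherford \cite{HR1} proved that their equivalence classes match homotopy classes of augmentations of the Chekanov-Eliashberg algebra, so that counting them gives a Legendrian invariant. Augmentations have since been identified with sheaves \cite{NRSSZ}, and generating families have been classified in terms of sheaves of spectra \cite{CoS}. Suitably weighted, the counts are governed by skein theory. Over $\F_q$ they are values of ruling polynomials \cite{HR2,NRSS}, and the $2$-graded ruling polynomial is an extreme coefficient of the HOMFLY-PT polynomial \cite{Ru1}.

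A much broader relation between skein theory and counting over finite fields has been predicted. Links in a thickened surface $\Sigma\times I$, modulo the HOMFLY-PT relations, form an algebra $\Sk(\Sigma)$ with two parameters $a$ and $z$. It quantizes the Goldman Lie algebra \cite{Tu2}. Morton and Samuelson \cite{MS} identified the skein algebra of the torus with a specialization of the spherical Hall algebra of an elliptic curve \cite{BS}. By way of mirror symmetry, this suggested that $\Sk(\Sigma)$ should always be a Hall algebra of the Fukaya category of $\Sigma$.

Cooper and Samuelson \cite{CS} found graded versions of the skein relation in such Hall algebras. Haiden \cite{Ha1,Ha2} defined a skein algebra of $\Z$-graded \emph{Legendrian} links and mapped it to the Hall algebra. He showed that the map is bijective for disks with marked points and injective for the annulus. Gorsky and Haiden \cite{GH} then developed Hall algebras and ruling counts for periodic Calabi-Yau categories. These Legendrian skein relations have no variable $a$, and stabilized links vanish under them. Our result concerns the skein algebra of smooth links.

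Let $\Hall(\Sigma)$ be the Hall algebra of the $\Z/2\Z$-graded Fukaya category of compact curves in $\Sigma$ over $\F_q$, defined by Bridgeland's construction \cite{Br} in Section~\ref{ss:hall}. Its \textbf{spherical subalgebra} $\Sph(\Sigma)$ is generated by the elements $e_{\gamma,r}$, where $e_{\gamma,r}$ is the sum over all rank $r$ monodromies on a primitive closed curve $\gamma$. As for an elliptic curve, it is necessary to pass to a subalgebra, because the number of local systems on a curve depends on $q$.

\begin{theorem}\label{t:main}
Let $\Sigma$ be a compact, connected, oriented surface with non-empty boundary, other than a disk. Let $q$ be a prime power and put $z=q^{1/2}-q^{-1/2}$. There is an isomorphism of $\C[a^{\pm1}]$-algebras
\[
\Psi:\Sk(\Sigma)\longrightarrow \Sph(\Sigma)\otimes\C[a^{\pm1}].
\]
If $\Lambda\subset\Sigma\times I$ is a Legendrian link with its contact framing and with plat front $T$, then $\Psi(\Lambda)$ is a polynomial in $a$ with constant term
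\[
q^{\nu(T)/2}\sum_{\mathcal C}\frac{[X_{\mathcal C}]}{|\Aut\mathcal C|}.
\]
Here $\mathcal C$ runs over the isomorphism classes of MCSs on $T$ over $\F_q$, $X_{\mathcal C}$ is the object of the Fukaya category underlying $\mathcal C$, and $\nu(T)$ is given by \eqref{eq:nu}.
\end{theorem}

The proof has two parts. First, Legendrian links span a $\C[a]$-lattice in $\Sk(\Sigma)$, and counting MCSs identifies its reduction at $a=0$ with $\Sph(\Sigma)$. Second, the mirror images of Legendrian links span a $\C[a^{-1}]$-lattice, and the intersection of the two lattices is a subalgebra that lifts the reduction. This is how a count that sees one extreme coefficient of each link determines the whole algebra.

The second part shows that the isomorphism type of the skein algebra is independent of $a$; see Corollary~\ref{c:indep}. Corollary~\ref{c:GLN} maps the spherical Hall algebra onto all the quantized $\GL_N$ character varieties of $\Sigma$, in analogy with the theorem of Schiffmann and Vasserot for elliptic curves \cite{SV}. Corollary~\ref{c:tb} bounds the Thurston-Bennequin number in $\Sigma\times I$ and shows that the bound is sharp exactly when an MCS exists. Results of this last kind were known for the disk \cite{Ru1} and the annulus \cite{Ru2,LR}. We do not treat closed surfaces, and we do not compare Bridgeland's product with the one in \cite{GH}.

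Section~\ref{s:background} describes fronts on $\Sigma$, normal rulings, the Hall algebra, and MCSs. Theorem~\ref{t:main} and the three corollaries are proved in Section~\ref{s:main}.

\section{Background}\label{s:background}

Fix $v\in\C^\times$, not a root of unity, and put $z=v-v^{-1}$. Whenever $\F_q$ appears, $v$ is the positive square root of $q$.

Present $\Sigma$ as a disk with $k\geq1$ untwisted bands, attached along $2k$ intervals on its right-hand side. These intervals are the \textbf{feet}. Number them from top to bottom, and write $\bar f$ for the other foot of the band attached at $f$.

\subsection{The Skein Algebra}

The \textbf{skein algebra} $\Sk(\Sigma)$ is the $\C[a^{\pm1}]$-module spanned by the isotopy classes of framed oriented links in $\Sigma\times I$, including the empty link, modulo the following relations. Diagrams that differ at one crossing satisfy $D_+-D_-=zD_0$. A negative kink contributes a factor $a$. A split trivial circle contributes $(a^{-1}-a)/z$. The product places the first link over the second.

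Changing every crossing of a diagram, multiplying by $(-1)^{\#\text{crossings}}$, and replacing $a$ by $-a^{-1}$ preserves the relations. This defines the \textbf{bar involution}, a $\C$-linear anti-automorphism of $\Sk(\Sigma)$.

We also use tangles in the disk with all of their ends on the right. An end has \textbf{parity} $0$ if it is oriented to the right and parity $1$ otherwise. Let $\epsilon$ be a sequence of $2n$ parities, $n$ of each kind; we call $n$ its \textbf{size}. A \textbf{pairing} matches the even ends of $\epsilon$ with the odd ends. Two pairs are \textbf{interlaced} if their ends alternate. Write $B_\epsilon$ for the skein module of tangles with ends $\epsilon$.

A tangle diagram is \textbf{layered} if it consists of arcs without self-crossings, ordered so that each passes over all later ones. Its class depends only on its pairing and on the order. We use three standard facts.

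\begin{enumerate}
\item[(F1)] Any family of layered tangles, one for each pairing, is a basis of $B_\epsilon$ over $\C[a^{\pm1}]$. Two such bases differ by a matrix that is unitriangular with respect to the number of interlaced pairs \cite{Tu1,Bru}.
\item[(F2)] Over $\C(a)$, the additive Karoubi envelope of the skein category of tangles is semisimple. For $r$ parallel strands next to $s$ oppositely oriented strands, the endomorphisms that factor through fewer strands form an ideal. It is spanned by the middle cap-cup composed on both sides with crossings of parallel strands, and the quotient is the product $H_r\otimes H_s$ of Hecke algebras \cite{KM,Bru}.
\item[(F3)] The module $\Sk(\Sigma)$ is the direct sum of the skein modules of the disk, over all ways of running strands through the bands, modulo sliding tangles through the bands; see \cite{Co}.
\end{enumerate}

\subsection{Fronts}

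A \textbf{front} is an oriented word in left cusps $L_i$, right cusps $R_i$, and crossings $\sigma_i$, read from left to right and starting with no strands. The subscript refers to strands $i$ and $i+1$, counted from the top. At a crossing the descending strand is in front. A crossing is \textbf{parallel} if its strands have the same parity and \textbf{mixed} otherwise. Parallel crossings are positive and mixed crossings are negative.

If a front $T$ has $r$ right cusps, its class $[T]\in B_\epsilon$ is $a^r$ times the class of its diagram. The skein relation gives
\begin{equation}\label{eq:quad}
\sigma_i^{-1}=\sigma_i-z\quad\text{(parallel)},\qquad
\sigma_i\sigma_i=1-zR_iL_i\quad\text{(mixed)}.
\end{equation}
A front is \textbf{plat} if it consists of a column of left cusps followed only by crossings.

A \textbf{boundary type} is a sequence $\epsilon$ divided into consecutive, possibly empty blocks, one for each foot, such that the block at $\bar f$ is obtained from the block at $f$ by changing every parity. It is \textbf{sorted} if, in each foot $f<\bar f$, the even ends precede the odd ends. A \textbf{front on $\Sigma$} is a front whose ends form a boundary type. Its \textbf{closure} is obtained by running the strands through the bands, with a half twist in the generators $\sigma_i$ inserted in each band. Thus the $i$-th end in $f$ is joined to the $i$-th end in $\bar f$. We write $\langle T\rangle\in\Sk(\Sigma)$ for the closure of $[T]$.

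A superscript $f$ on a letter means that its position is counted within the foot $f$. Sliding a crossing or a cusp through a band gives
\begin{equation}\label{eq:slide}
\langle T\sigma_i^f\rangle=\langle T\sigma_i^{\bar f}\rangle,\qquad
\langle TL_i^f\rangle=\langle TR_i^{\bar f}\rangle.
\end{equation}
In the second relation, the half twist puts a negative kink on the cusp, which accounts for the factor $a$ carried by $R_i$.

Given fronts $T_1,T_2$ on $\Sigma$, draw $T_1$ above $T_2$. Then let the ends of $T_1$ descend, with as few crossings as possible, until each foot contains its ends from $T_1$ followed by its ends from $T_2$. Call the result $T_1*T_2$. In its closure the strands of $T_1$ pass over those of $T_2$ everywhere, including in the half twists. Hence
\begin{equation}\label{eq:stack}
\langle T_1*T_2\rangle=\langle T_1\rangle\langle T_2\rangle .
\end{equation}

\begin{remark}
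Closures are Legendrian links in the following sense. Take a Legendrian graph in $\R^3$ whose front has one vertex with $2k$ edges leaving to the right, the edges $f$ and $\bar f$ meeting at a right cusp. Its ribbon is $\Sigma$, and we give $\Sigma\times I$ the contact structure of its standard neighborhood. Placing $T$ at the vertex and taking Reeb push-offs of the edges produces a Legendrian link. With the contact framing, its skein class is $\langle T\rangle$. The half twists appear because strands stacked in the $I$ direction are drawn side by side.

Every Legendrian link in $\Sigma\times I$ can be put in this form by stretching the contact $1$-handles, as in Gompf's normal form \cite{Go}. Pushing the right cusps through a band and pulling the left cusps to the left then makes the front plat. The construction of $\Psi$ uses only the diagrams.
\end{remark}

\subsection{Normal Rulings}

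Let $P_\epsilon$ be the complex vector space with basis the pairings of $\epsilon$. Letters act on the right as follows.
\begin{enumerate}
\item $L_i$ inserts the pair $\{i,i+1\}$.
\item $R_i$ deletes the pair $\{i,i+1\}$ and multiplies by $z^{-1}$. It gives $0$ if this pair is absent.
\item $w\sigma_i=0$ if $w$ contains $\{i,i+1\}$. Otherwise, let $w'$ be obtained from $w$ by exchanging the ends $i$ and $i+1$. Then $w\sigma_i=w'+zw$ if the crossing is parallel and the two pairs involved are not interlaced in $w$. In the remaining cases $w\sigma_i=w'$.
\end{enumerate}
Applying a front $T$ to the empty pairing gives a vector $\rho(T)\in P_\epsilon$. Its coefficients count the $2$-graded normal rulings of $T$; see \cite{CP,Su}.

\begin{theorem}[Rutherford \cite{Ru1}]\label{t:ruth}
If the front $T$ has no ends, then $[T]$ is a polynomial in $a$ with constant term $\rho(T)$.
\end{theorem}

\subsection{The Hall Algebra}\label{ss:hall}

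Complexes are finite dimensional and $\Z/2\Z$-graded over $\F_q$. Filtrations are decreasing filtrations by subcomplexes, and a \textbf{flag} is a filtration whose steps have one-dimensional quotients.

\begin{definition}
An \textbf{object} $X=(A,\theta)$ consists of:
\begin{enumerate}
\item an acyclic complex with a filtration $A=A_1\supset\dots\supset A_{2k+1}=0$, whose graded pieces we write as $V_f=A_f/A_{f+1}$;
\item odd linear isomorphisms $\theta_f:V_f\to V_{\bar f}$ that commute with the differentials and satisfy $\theta_{\bar f}=\theta_f^{-1}$.
\end{enumerate}
Morphisms are even filtered chain maps compatible with $\theta$. A sequence is exact if it is exact on each $V_f$. The \textbf{size} of $X$ is $\frac12\dim A$, and $X$ is \textbf{minimal} if every $V_f$ has zero differential.
\end{definition}

Acyclic complexes with $2k$ filtration steps model the Fukaya category of a disk with $2k$ stops, and $\theta$ glues them along the bands. Inverting the morphisms that are quasi-isomorphisms on each $V_f$ gives the ribbon graph model of the $\Z/2\Z$-graded Fukaya category of compact curves in $\Sigma$; compare \cite{DK,HKK}. This is the model we use.

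An \textbf{arc} is a filtered complex with a homogeneous basis $x,dx$. These two vectors are its ends, and each belongs to a specified step. By Barannikov's normal form \cite{Ba}, every acyclic filtered complex is a direct sum of arcs, uniquely up to isomorphism. In particular, acyclic complexes with a flag are classified by pairings.

Given a step $g$, order the other steps cyclically:
\[
g+1\prec_g g+2\prec_g\dots\prec_g1\prec_g\dots\prec_g g-1.
\]
Checking the possible positions of the ends gives the following.
\begin{enumerate}
\item[(F4)] Suppose that arcs $c,c'$ each have exactly one end in step $g$, that these ends have the same parity, and that the other ends lie in steps $h,h'$. There is a filtered chain map $c\to c'$ matching the ends in step $g$ if and only if $h\preceq_g h'$. If $h=h'$, it is the identity. Otherwise it vanishes on all the other graded pieces.
\end{enumerate}

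For objects $X,Y$, let $x_f,y_f\in\Z^2$ be the graded dimensions of their pieces $V_f$, and set
\[
\langle X,Y\rangle=\sum_{f<g}x_f\cdot y_g+\sum_{f<\bar f}x_f\cdot y_f.
\]
This is the dimension of the space of morphisms $X\to Y$ when differentials are ignored. Following Bridgeland \cite{Br}, give the complex span of the isomorphism classes $[X]$ the associative product
\begin{equation}\label{eq:hall}
\frac{[X]}{|\Aut X|}*\frac{[Y]}{|\Aut Y|}
=v^{\langle X,Y\rangle}\sum_{[E]}\#\{Y'\subset E: Y'\cong Y,\ E/Y'\cong X\}\frac{[E]}{|\Aut E|}.
\end{equation}

For $f<\bar f$ and a parity $p$, let $K_p=K_{f,p}$ be the object with an arc $x,dx$ in the foot $f$, where $x$ has parity $p$, and an arc $x',dx'$ in the foot $\bar f$, where $x'=\theta x$. A morphism $K_p\to X$ is given by the images of $x$ and $x'$, subject only to compatibility with $\theta$. A morphism $X\to K_p$ is given in the same way by two functionals, the coefficients of $dx$ and $dx'$. Writing $\hom$ for $\dim\Hom$ and using superscripts for parity, we get
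\begin{equation}\label{eq:homK}
\begin{aligned}
\hom(K_p,X)&=\dim A_f^{p}+\dim A_{\bar f+1}^{p+1},\\
\hom(X,K_p)&=\dim (A/A_{f+1})^{p+1}+\dim (A/A_{\bar f})^{p}.
\end{aligned}
\end{equation}
Both functors are exact, so $K_p$ is projective and injective. Consequently every object is, uniquely up to isomorphism, the sum of a minimal object and copies of the $K_{f,p}$. Moreover,
\begin{equation}\label{eq:K}
\begin{aligned}
{[K_p]*[X]}&=v^{\hom(K_{p+1},X)-\hom(K_p,X)}[K_p\oplus X],\\
[X]*[K_p]&=v^{\hom(X,K_{p+1})-\hom(X,K_p)}[K_p\oplus X].
\end{aligned}
\end{equation}
The exponents agree by \eqref{eq:homK}, because $\chi(A)=0$ and $\chi(V_f)+\chi(V_{\bar f})=0$. So $[K_p]$ is central. The \textbf{Hall algebra} $\Hall(\Sigma)$ is the quotient by all the relations $[K_{f,p}]=1$. The classes of minimal objects form a basis of it.

An oriented closed curve is recorded by the cyclic word of feet through which it leaves the disk. Non-trivial conjugacy classes in $\pi_1(\Sigma)$ correspond to cyclically reduced words, that is, those in which $f$ is never followed by $\bar f$. Let $\gamma$ be such a word that is \textbf{primitive}, meaning not a proper power, and let $\mu\in\GL_r(\F_q)$. For each passage of $\gamma$ through the disk, take $r$ copies of an arc with its odd end at the entrance and its even end at the exit. Glue these along $\gamma$ with total monodromy $\mu$. The result is a minimal object $(\gamma,\mu)$. We put
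\[
e_{\gamma,r}=\sum_{\mu\in\GL_r(\F_q)}[(\gamma,\mu)],
\]
and $\Sph(\Sigma)$ is the subalgebra generated by these elements.

\subsection{Morse Complex Sequences}

A \textbf{flag on an object} $X$ is a flag on $A$ that refines the given filtration and whose induced flags on the $V_f$ are matched by $\theta$. It has a boundary type and a pairing.

\begin{definition}
Let $T$ be a plat front on $\Sigma$ with crossings $\sigma_{i_1},\dots,\sigma_{i_m}$. An \textbf{MCS} $\mathcal C$ on $T$ is an object $X_{\mathcal C}=(A,\theta)$ together with flags $F^0,\dots,F^m$ on $A$, with parities prescribed by the strands of $T$, such that:
\begin{enumerate}
\item the pairing of $F^0$ is the one given by the left cusps;
\item $F^{j-1}$ and $F^j$ differ precisely in the subspace that separates strand $i_j$ from strand $i_j+1$;
\item $F^m$ is a flag on $X_{\mathcal C}$ with the boundary type of $T$.
\end{enumerate}
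An isomorphism of MCSs is an isomorphism of objects that preserves all of the flags.
\end{definition}

In bases adapted to the flags, an MCS becomes a sequence of triangular differentials related by transpositions and handleslides, as in \cite{He,HR1}.

\section{The Main Result}\label{s:main}

We begin with two lemmas about the disk. Let $\mathcal T_\epsilon\subset B_\epsilon$ be the $\C[a]$-span of the fronts, and let $\mathcal D_\epsilon\subset B_\epsilon$ be the $\C$-span of the layered tangles.

\begin{lemma}\label{l:disk}
We have $\mathcal T_\epsilon=\mathcal D_\epsilon\otimes\C[a]$, and $T\mapsto\rho(T)$ induces an isomorphism
\[
\mathcal D_\epsilon=\mathcal T_\epsilon/a\mathcal T_\epsilon\longrightarrow P_\epsilon.
\]
Left cusps and parallel crossings preserve the spaces $\mathcal D_\epsilon$.
\end{lemma}

\begin{proof}
Every layered tangle is represented by a plat front. To see this, draw one left cusp for each arc, in the given order, and move the ends to their places by a permutation braid in the $\sigma_i$, keeping the two ends of each cusp in order.

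Suppose that $w$ pairs $1$ with $j$, and let $w^-$ consist of the other pairs. Define recursively
\[
\Delta_w=\Delta_{w^-}L_1\sigma_2\cdots\sigma_{j-1}.
\]
This front is layered. In every term of $\rho(\Delta_w)$, the partner of $1$ is at most $j$. The terms in which it equals $j$ are obtained from $\rho(\Delta_{w^-})$ by inserting $\{1,j\}$. By induction, the $\rho(\Delta_w)$ form a basis of $P_\epsilon$.

Given a front $T$, use (F1) to write $[T]=\sum_w c_w[\Delta_w]$ with $c_w\in\C[a^{\pm1}]$. Close both sides with the reflection $\Delta_u^*$ of $\Delta_u$ in a vertical line. On pairings, $\sigma_i$ is symmetric and $zR_i$ is the transpose of $L_i$. Hence Theorem~\ref{t:ruth} shows that $[T\Delta_u^*]$ is a polynomial with constant term $z^{-n}\rho(T)\cdot\rho(\Delta_u)$. In particular, the matrix $([\Delta_w\Delta_u^*])$ is polynomial and is invertible at $a=0$. Therefore $c_w\in\C[a]$ and $\rho(T)=\sum_wc_w(0)\rho(\Delta_w)$. Thus the $[\Delta_w]$ form a $\C[a]$-basis of $\mathcal T_\epsilon$, and $\rho$ identifies $\mathcal T_\epsilon/a\mathcal T_\epsilon$ with $P_\epsilon$.

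Any other layered basis lies in $\mathcal T_\epsilon$ and, by unitriangularity, is also a $\C[a]$-basis. The bar involution preserves layered tangles up to sign. So if $T$ is layered, we may apply it to the expansion of $[T]$ and conclude that $c_w(-a^{-1})$ is also a polynomial in $a$. Then $c_w$ is constant, and $\mathcal D_\epsilon$ is the $\C$-span of the $[\Delta_w]$.

Finally, adding a left cusp keeps a tangle layered. So does one of $\sigma_i^{\pm1}$, when the two strands are parallel, and \eqref{eq:quad} handles the other.
\end{proof}

An acyclic complex with a flag whose pairing $w$ has size $n$ has $(q-1)^nq^{Z(w)}$ automorphisms. Here $Z(w)$ is the total dimension of the spaces of filtered chain maps between distinct arcs. For $y=\sum y_ww\in P_\epsilon$, define a function on acyclic complexes with a flag of parities $\epsilon$ by
\[
\varphi_y(A,F)=v^{Z(w)}y_w,\qquad w\text{ the pairing of }F.
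\]
The next lemma is a form of the relation between rulings and point counts found in \cite{HR2,Su,Ha2}.

\begin{lemma}\label{l:pencil}
Let $\delta=1$ if $\sigma_i$ is parallel and $\delta=0$ if it is mixed. Then
\[
\varphi_{y\sigma_i}(A,F)=v^{-\delta}\sum_{F'}\varphi_y(A,F'),
\]
where $F'$ runs over the flags that differ from $F$ precisely between steps $i$ and $i+1$.
\end{lemma}

\begin{proof}
In the mixed case, there is no such $F'$ if $i$ and $i+1$ are paired. Otherwise there is exactly one. Its pairing has the two ends exchanged, and it has the same automorphism group as $F$.

In the parallel case, merge the two steps into one. By (F4), the automorphisms of the resulting filtered complex act on this two-dimensional graded piece through a Borel subgroup. The fixed line gives the pairing in which the two arcs are interlaced. The other $q$ lines form one orbit and give the pairing in which they are not. Thus $Z$ is larger by $1$ for the interlaced pairing. The formula now follows from $v^{-1}q=v$ and $v^{-1}(q-1)=z$.
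\end{proof}

\begin{definition}\label{d:phi}
For a boundary type $\epsilon$ of size $n$, with $x_f^p$ ends of parity $p$ in the foot $f$, let
\[
\kappa(\epsilon)=\frac{n^2}{2}-\sum_{f<\bar f}\left[\binom{x_f^0}{2}+\binom{x_f^1}{2}\right].
\]
For a pairing $w$ of $\epsilon$, let $m(w)=\sum [X]/|\Aut(X,F)|$, summed over the isomorphism classes of objects with a flag of type $\epsilon$ and pairing $w$. Define a linear map $\Phi:P_\epsilon\to\Hall(\Sigma)$ by
\[
\Phi(w)=v^{\kappa(\epsilon)+Z(w)}m(w).
\]
\end{definition}

Equivalently,
\begin{equation}\label{eq:phi}
\Phi(y)=v^{\kappa(\epsilon)}\sum_{[X]}\frac{[X]}{|\Aut X|}\sum_F\varphi_y(A,F),
\end{equation}
where $F$ runs over the flags of type $\epsilon$ on $X$.

The pairing given by a column of $n$ cusps has $Z=\binom n2$. So if $T$ is a plat front on $\Sigma$ with $n_+(T)$ parallel crossings, repeated use of Lemma~\ref{l:pencil} gives
\begin{equation}\label{eq:nu}
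\Phi(\rho(T))=v^{\nu(T)}\sum_{\mathcal C}\frac{[X_{\mathcal C}]}{|\Aut\mathcal C|},
\qquad \nu(T)=\kappa(\epsilon)+\binom n2-n_+(T).
\end{equation}

Let $M$ be the $\C[a]$-module obtained from $\bigoplus_\epsilon\mathcal T_\epsilon$, summed over all boundary types, by imposing the relations \eqref{eq:slide}. Theorem~\ref{t:main} reduces to five lemmas about $M$. The first two concern skein theory, and the last three compare $M/aM$ with the Hall algebra.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:lattice}, $M$ is a $\C[a]$-subalgebra of $\Sk(\Sigma)$. By Lemma~\ref{l:balanced}, it contains a $\C$-subalgebra $S$ with $M=S\otimes\C[a]$ and $\Sk(\Sigma)=S\otimes\C[a^{\pm1}]$. In particular, $S\to M/aM$ is an isomorphism of algebras. By Lemmas~\ref{l:hom}, \ref{l:inj}, and \ref{l:image}, $\Phi$ induces an isomorphism of algebras $M/aM\to\Sph(\Sigma)$. Let $\Psi$ be the $\C[a^{\pm1}]$-linear extension of the composite $S\to\Sph(\Sigma)$.

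The class $\langle T\rangle$ lies in $M$, so $\Psi\langle T\rangle$ is a polynomial in $a$ with constant term $\Phi(\rho(T))$. For a plat front, this term is computed by \eqref{eq:nu}.
\end{proof}

Let $M_{\le n}\subset M$ be spanned by the fronts of size at most $n$. A \textbf{turnback} in a pairing is a pair with both ends in one foot. Let $Q_\epsilon$ be the quotient of $P_\epsilon$ by the span of the pairings with a turnback. Parallel crossings within the feet act on $Q_\epsilon$. Put
\[
N_n=\bigoplus_{\epsilon}\ Q_\epsilon\Big/\sum_{f,i}Q_\epsilon\,(\sigma_i^f-\sigma_i^{\bar f}),
\]
where $\epsilon$ runs over the sorted boundary types of size $n$ and the crossings are parallel.

\begin{lemma}\label{l:lattice}
The module $M$ embeds in $\Sk(\Sigma)$ as a subalgebra, $M[a^{-1}]=\Sk(\Sigma)$, and
\[
M_{\le n}/M_{\le n-1}=N_n\otimes\C[a].
\]
Under this identification, $N_n$ is spanned by the closures of layered tangles of sorted type.
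\end{lemma}

\begin{proof}
Once $a$ is inverted, the letters $L_i,R_i,\sigma_i$ generate all tangles. So $M[a^{-1}]=\Sk(\Sigma)$ by (F3).

\textbf{Generators.} Let $T$ have size $n$, and let $\sigma_i^f$ be mixed. By \eqref{eq:quad} and \eqref{eq:slide},
\[
T=T\sigma_i^f\sigma_i^{\bar f}+z\,TR_i^fR_i^{\bar f}\quad\text{in }M.
\]
The last front has smaller size. Hence sorted types generate $M_{\le n}/M_{\le n-1}$.

Let $\epsilon$ be sorted. Let $J_\epsilon\subset\mathcal D_\epsilon$ be spanned by the tangles $UL^f\beta$, where $U$ is layered, $L^f$ is a cusp at the place in a foot $f$ where the parity changes, and $\beta$ is a word in parallel crossings of $f$. Sliding $\beta$ and then $L^f$ through the band shows that $J_\epsilon$ maps to $M_{\le n-1}$.

Identify $\mathcal D_\epsilon$ with $P_\epsilon$ by Lemma~\ref{l:disk}. For a fixed $f$, the span of the $UL^f\beta$ lies in the span of the pairings with a turnback in $f$. It contains every pairing that includes the pair created by $L^f$. If it contains $w$, then the formula for $w\sigma_i^f$ shows that it contains the pairing with the two ends exchanged. So $J_\epsilon$ is exactly the span of the pairings with a turnback. We obtain a surjection
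\begin{equation}\label{eq:surj}
N_n\otimes\C[a]\longrightarrow M_{\le n}/M_{\le n-1}.
\end{equation}

\textbf{Independence.} Extend scalars to $\C(a)$. For a sorted parity sequence $\eta$ in one band, let $\eta^{\mathrm{top}}$ be the sum of the simple summands of $\eta$ that do not occur in shorter sequences. By (F2), the objects $\eta^{\mathrm{top}}$ are mutually orthogonal, every simple object occurs in one of them, and their endomorphism algebras are the $H_r\otimes H_s$.

The quotient in (F3) is a tensor product over the tangle category of each band. It can therefore be computed using only the objects $\eta^{\mathrm{top}}$. Projecting $B_\epsilon$ to these summands in all the feet is the same as dividing by $J_\epsilon$, and the relations that remain are $\sigma_i^f=\sigma_i^{\bar f}$. Thus
\[
\Sk(\Sigma)\otimes\C(a)\cong\bigoplus_nN_n\otimes\C(a).
\]
A tangle of sorted type and size $n$ maps to its class in the $n$-th summand, plus terms in earlier summands.

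Now lift a basis of each $N_n$ to $M_{\le n}$. The lifts generate $M$ by \eqref{eq:surj}, and they are independent in $\Sk(\Sigma)\otimes\C(a)$. So they form a basis of $M$, the map \eqref{eq:surj} is bijective, and $M$ embeds in $\Sk(\Sigma)$. It is a subalgebra by \eqref{eq:stack}.
\end{proof}

Let $\overline M$ be the image of $M$ under the bar involution. It is a $\C[a^{-1}]$-subalgebra of $\Sk(\Sigma)$. The next lemma says that the two lattices are balanced, in the sense used by Kashiwara to construct global bases \cite{Ka}.

\begin{lemma}\label{l:balanced}
The $\C$-algebra $S=M\cap\overline M$ satisfies $M=S\otimes\C[a]$ and $\Sk(\Sigma)=S\otimes\C[a^{\pm1}]$.
\end{lemma}

\begin{proof}
The module $\Sk_{\le n}=M_{\le n}[a^{-1}]$ is spanned by the links that meet the cocore disks of the thickened bands in at most $n$ points. It is preserved by the bar involution. By Lemma~\ref{l:lattice},
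\[
\Sk_{\le n}/\Sk_{\le n-1}=N_n\otimes\C[a^{\pm1}].
\]

We claim that the subspace $N_n$ is also preserved. Consider the diagrams that consist of a layered tangle of size $n$ in the disk and an arbitrary braid in each band. This class is closed under changing all crossings, and it includes a spanning set of $N_n$. So it suffices to show that each such diagram lies in $N_n$ modulo $\Sk_{\le n-1}$.

Write the braid in each band as $\beta\tau\beta'$, where $\tau$ is the half twist on a sorted sequence of strands. We absorb the crossings of $\beta$ and $\beta'$ into the disk, one at a time. At a parallel crossing, the tangle stays in the $\C$-span of the layered tangles by Lemma~\ref{l:disk}. At a mixed crossing whose two ends lie on the same arc, the link lies in $\Sk_{\le n-1}$. At any other mixed crossing, one of the two signs keeps the tangle layered. The two signs agree modulo $\Sk_{\le n-1}$, because their difference has a cap and a cup in the band. This proves the claim.

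It follows that $\overline M_{\le n}/\overline M_{\le n-1}=N_n\otimes\C[a^{-1}]$. Suppose inductively that elements $s_j\in S$ form both a $\C[a]$-basis of $M_{\le n-1}$ and a $\C[a^{-1}]$-basis of $\overline M_{\le n-1}$. Given $y\in N_n$, choose lifts $y'\in M_{\le n}$ and $y''\in\overline M_{\le n}$. Write
\[
y'-y''=\sum_j(c_j^++c_j^-)s_j,\qquad c_j^\pm\in\C[a^{\pm1}],
\]
with $c_j^+$ a polynomial in $a$ and $c_j^-$ a polynomial in $a^{-1}$. Then
\[
y'-\sum_jc_j^+s_j=y''+\sum_jc_j^-s_j
\]
is a lift of $y$ that lies in $S$. Doing this for a basis of $N_n$ continues the induction. We obtain a common basis of $M$ and $\overline M$. Since $\C[a]\cap\C[a^{-1}]=\C$, its $\C$-span is $S$.
\end{proof}

By Lemma~\ref{l:disk}, $M/aM$ is the quotient of $\bigoplus_\epsilon P_\epsilon$ by the relations \eqref{eq:slide}.

\begin{lemma}\label{l:hom}
The map $\Phi$ induces a homomorphism of algebras $M/aM\to\Hall(\Sigma)$.
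\end{lemma}

\begin{proof}
\textbf{Crossing.} By \eqref{eq:phi} and Lemma~\ref{l:pencil}, $\Phi(y\sigma_i^f)$ and $\Phi(y\sigma_i^{\bar f})$ are the same multiple of the same sum. This sum runs over the flags on $A$ that refine the filtration and are matched by $\theta$, except that the flags on $V_f$ and $V_{\bar f}$ differ precisely between steps $i$ and $i+1$.

\textbf{Cusp.} Let $w$ be a pairing. If it does not pair the ends $i,i+1$ of $\bar f$, then $wR_i^{\bar f}=0$. In that case $m(wL_i^f)=0$ as well, since $\theta$ cannot match an acyclic two-dimensional subquotient with one whose differential is zero.

It remains to prove that $\Phi(w^+)=z^{-1}\Phi(w^-)$, where $w^+$ is obtained from $w^-$ by inserting an adjacent pair at the same position in $f$ and in $\bar f$. We may assume that $f<\bar f$. Let $w^-$ have size $n$, and let $p$ be the parity of the upper new end in $f$. We count ends of $w^-$ as follows, with unprimed letters for parity $p$ and primed letters for parity $p+1$:
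\[
\begin{array}{ll}
\alpha,\alpha':\ \text{ends below the new pair in }f;&
\beta,\beta':\ \text{ends below the new pair in }\bar f;\\
t,t':\ \text{ends in }f;&
u,u':\ \text{ends in }f\text{ below the new pair.}
\end{array}
\]

Consider triples $(X,F,\iota)$, where $F$ is a flag on $X$ with pairing $w^+$ and $\iota:K_p\to X$ sends $x$ to a generator of the upper new step in $f$. Given $(X,F)$, there are $(q-1)q^{\alpha+1}$ choices for $\iota(x)$, and then $q^{\beta'-u}$ choices for $\iota(x')$. So there are $(q-1)q^{h_1}$ choices of $\iota$, where
\[
h_1=\alpha+\beta'-u+1.
\]

Choose a functional that equals $1$ on $\iota(dx)$ and vanishes on the lower steps of $F$, and choose a matching functional at $\bar f$. They define a flag-preserving morphism $X\to K_p$ whose composite with $\iota$ is invertible. So the triple is isomorphic to $X^-\oplus K_p$, where $X^-=X/\iota(K_p)$ has a flag $F^-$ with pairing $w^-$. Thus isomorphism classes of triples correspond to isomorphism classes of pairs $(X^-,F^-)$.

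The automorphism group of the triple is an extension of $\Aut(X^-,F^-)$ by the space of flag-preserving morphisms $X^-\to K_p$. Counting the two functionals gives the dimension of this space as
\[
h_2=(n-\alpha')+(n-\beta-t'+u').
\]
By \eqref{eq:homK} and \eqref{eq:K}, $[X^-\oplus K_p]=v^{h_3}[X^-]$ in $\Hall(\Sigma)$, where
\[
h_3=(\alpha+t-u)+(\beta'-u)-(\alpha'+t'-u')-(\beta-u').
\]
Counting the triples in these two ways yields
\[
m(w^+)=(q-1)^{-1}v^{h_3-2h_1-2h_2}\,m(w^-).
\]

In passing from $w^-$ to $w^+$, the numbers $Z$ and $\kappa$ increase by
\[
(\alpha+n-\alpha')+(\beta'+n-\beta)+1\qquad\text{and}\qquad 2n+2-t-t',
\]
respectively. The sum of these increases and $h_3-2h_1-2h_2$ is $1$. Therefore
\[
\Phi(w^+)=\frac{v}{q-1}\Phi(w^-)=z^{-1}\Phi(w^-).
\]

\textbf{Product.} Plat fronts span $M$, so let $T_1,T_2$ be plat and put $T=T_1*T_2$. We claim that an MCS on $T$ is the same as an object $E$ with a subobject $Y$, an MCS on $T_2$ with underlying object $Y$, and an MCS on $T_1$ with underlying object $X=E/Y$.

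Given an MCS on $T$, the cusps of $T_2$ determine an acyclic subcomplex $A'$ belonging to the first flag. The crossings of $T_1$ and $T_2$ change only the flags on $A/A'$ and on $A'$. The remaining crossings form a reduced word for a shuffle. Along this word the flags induced on $A'$ and $A/A'$ do not change, and the intersections of $A'$ with the last flag $F$ jump precisely at the ends of $T_2$. Those ends come last in each foot. So the graded pieces of $A'$ are matched by $\theta$, and $A'$ defines a subobject.

Conversely, the last flags on $Y$ and $X$ combine to give flags on the graded pieces of $E$, and hence a flag $F$ on $E$. They also give a flag on $A$ that passes through $A'$. The relative position of these two flags is the shuffle, so there is a unique sequence of flags between them along the given reduced word. Each subspace in this sequence has the form $F_j+(A'\cap F_l)$, and is therefore a subcomplex. This proves the claim.

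By \eqref{eq:hall} and \eqref{eq:nu}, it remains to compare powers of $v$. Let $n_1,n_2$ be the sizes of $T_1,T_2$. The shuffle has $\sum_{f>g}x_f\cdot y_g$ parallel crossings, and $2n_1n_2=\sum_{f,g}x_f\cdot y_g$. Hence
\[
\nu(T)-\nu(T_1)-\nu(T_2)=2n_1n_2-\sum_{f<\bar f}x_f\cdot y_f-\sum_{f>g}x_f\cdot y_g=\langle X,Y\rangle.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:inj}
The homomorphism $\Phi$ is injective. More precisely, it maps $M_{\le n}$ to the span of the minimal objects of size at most $n$, and it embeds $N_n$ in the span of the minimal objects of size $n$.
\end{lemma}

\begin{proof}
An object with a flag is minimal if and only if the pairing has no turnback. A non-minimal object is a multiple of a smaller object in $\Hall(\Sigma)$. So it is enough to prove the last assertion. Distinct sorted types give objects of distinct graded dimensions, so we fix one sorted type $\epsilon$.

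The map $y\mapsto\varphi_y$ identifies $Q_\epsilon$ with the space of functions on isomorphism classes of pairs $(A,F)$, where the graded pieces $V_f$ of $A$ have zero differential and $F$ refines the filtration. Fix the filtered complex $A$. Put
\[
G=\prod_{f<\bar f}\GL(V_f^0)\times\GL(V_f^1),
\]
and let $\mathcal B$ be the finite set of complete flags for $G$. Choose identifications of each $V_{\bar f}$ with $V_f$. Then the possible $\theta$ form the group $G$, and the possible $F$ form $\mathcal B\times\mathcal B$. So $A$ contributes the summand
\[
\End(\C[\mathcal B])^{\Aut A}
\]
to $Q_\epsilon$. By Lemma~\ref{l:pencil}, $\sigma_i^f$ and $\sigma_i^{\bar f}$ act on this summand as left and right multiplication by the generators of the Hecke algebra $H=\End_G(\C[\mathcal B])$.

By \eqref{eq:phi}, the coefficient of $[(A,\theta)]$ in $\Phi(y)$ is a non-zero multiple of $\sum_{F\in\mathcal B}\varphi_y(F,\theta F)$. This is the trace of $\varphi_y\theta$ on $\C[\mathcal B]$. Decompose $\C[\mathcal B]=\bigoplus_\lambda U_\lambda\otimes S_\lambda$, where the $U_\lambda$ are distinct irreducible $G$-modules and the $S_\lambda$ are the irreducible $H$-modules. Then
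\[
\End(\C[\mathcal B])\big/[H,\End(\C[\mathcal B])]=\bigoplus_\lambda\End(U_\lambda),
\]
and taking traces against $\theta$ embeds this space in the functions on $G$. Taking invariants under the finite group $\Aut A$ is exact. Hence the kernel on $Q_\epsilon$ is precisely the subspace divided out in the definition of $N_n$.
\end{proof}

The first step of the next proof adapts an argument from Lusztig's theory of parabolic character sheaves \cite{Lu}. The last step uses the functorial filtrations of Gelfand and Ponomarev \cite{GP}.

\begin{lemma}\label{l:image}
The image of $\Phi$ is $\Sph(\Sigma)$. A basis is obtained by taking one product $e_{\gamma_1,r_1}*\dots*e_{\gamma_s,r_s}$ for each finite multiset of pairs $(\gamma,r)$.
\end{lemma}

\begin{proof}
\textbf{The generators lie in the image.} Let $A$ be the filtered complex of $(\gamma,\mu)$; it does not depend on $\mu$. Regard $\theta$ as the collection of maps $V_f^0\to V_{\bar f}^1$, over all feet $f$. Both of these spaces have one block $\F_q^r$ for each \textbf{passage} of $\gamma$ through a band starting at $f$.

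Since $\gamma$ is primitive, two distinct passages $s,t$ starting at $f$ have different futures. Let $d(s,t)\ge1$ be the number of visits to the disk up to and including the first one at which they leave by different feet. If they enter at $g$ on that visit, order $s$ and $t$ by comparing their exits under $\prec_g$. This is a lexicographic total order. If $d(s,t)>1$, the next passages $s^+,t^+$ are in the same order, and $d(s^+,t^+)=d(s,t)-1$.

Let $\Pi$ be the parabolic group of those $\theta$ that map each block $s$ into the sum of the blocks $t\geq s$. Write $\theta\in\Pi$ as $u\ell$, where $\ell$ is block diagonal and $u$ is block unipotent. By (F4), there is an automorphism of $A$ that acts by $u$ on the odd graded pieces. On the even pieces it acts by the matrix $u^+$ obtained by moving the $(s,t)$ entry of $u$ to $(s^+,t^+)$ when $d(s,t)>1$ and discarding it when $d(s,t)=1$. Hence
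\[
(A,u\ell)\cong(A,\ell u^+)=(A,(\ell u^+\ell^{-1})\ell).
\]
This lowers the largest value of $d$ at a non-zero off-diagonal entry. Repeating it gives $(A,\theta)\cong(A,\ell)$. So $\sum_{\theta\in\Pi}[(A,\theta)]$ is a positive multiple of $e_{\gamma,r}$.

On the other hand, $\Pi$ is a union of cosets of a Borel subgroup. Each coset consists of all the $\theta$ that match a given choice of flags on the $V_f$. The sum of $[(A,\theta)]$ over such a coset is a multiple of some $m(w)$. Therefore $e_{\gamma,r}$ is in the image of $\Phi$.

\textbf{Dimension.} The crossings act on $Q_\epsilon$ by matrices that are polynomial in $z$. They satisfy the Hecke relations for infinitely many $z$, and hence for all $z$. The Hecke algebras are semisimple for every real $z$, so the multiplicities of the irreducible bimodules in $Q_\epsilon$ are constant along the real line. Thus $\dim N_n$ may be computed at $z=0$.

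At $z=0$ the crossings permute the pairings. So $\dim N_n$ is the number of pairings of sorted type and size $n$ without turnbacks, up to permutations of equally oriented strands in each band. Reading off the closed curves identifies these with the multisets of cyclically reduced words of total length $n$. Each such word is uniquely $\gamma^r$ with $\gamma$ primitive. Hence $\dim N_n$ is the number of products in the statement for which $\sum r_i|\gamma_i|=n$.

By Lemma~\ref{l:inj}, it now suffices to show that the components of these products on minimal objects of size $n$ are linearly independent.

\textbf{Independence.} Let $X$ be minimal. By (F4), each $V_g$ has a functorial filtration by the position of the other end of an arc, and each graded piece is functorially identified with a graded piece at that other end. Using $\theta$, the space $W_f=V_f^0$ therefore has two filtrations. Write their graded pieces as $W_{gf}$ and $W_{fh}$, according to the previous exit $g$ and the next exit $h$.

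Inductively, suppose that for a reduced word $\omega$ the space $W_\omega$ has two filtrations, with graded pieces $W_{g\omega}$ and $W_{\omega h}$. Let $W_{g\omega h}$ be its bigraded pieces. These give the two filtrations for words that are one letter longer.

For $(\gamma,\mu)$, the space $W_\omega$ has one block for each occurrence of $\omega$ in $\gamma$, read periodically. A sufficiently long word occurs in at most one position among all primitive curves of length at most $n$. Thus, for a direct sum of objects $(\gamma,\mu)$, the spaces $W_\omega$ for long $\omega$, with the identifications between successive ones, recover the total monodromy on each $\gamma$.

Define a sequence of integers $I(X)=(I_1,I_2,\dots)$ as follows. Let $I_1=\sum_c\hom(c,A)$, where $c$ runs over the arcs that join distinct feet and the maps are filtered chain maps. Let $I_{j+1}$ be the sum, over the words $\omega$ of length $j$, of the dimensions of all intersections of a step of one filtration of $W_\omega$ with a step of the other. The sequence $I$ is additive under direct sums, and $I(\gamma,\mu)$ depends only on $\gamma$ and the rank of $\mu$.

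For an exact sequence $0\to Y\to E\to X\to0$ of minimal objects, we claim that
\begin{equation}\label{eq:lex}
I(E)\le I(X)+I(Y)
\end{equation}
in the lexicographic order, and that equality forces every $W_\omega$ to be exact on this sequence. The inequality holds for $I_1$ because $\Hom(c,-)$ is left exact. If $I_1$ is additive, every arc of $X$ lifts to $E$, so the sequence of filtered complexes splits. Then the steps of both filtrations of each $W_f$ are exact. Suppose next that the steps of both filtrations of each $W_\omega$ of length $j$ are exact. Their intersections are left exact, which gives the inequality for $I_{j+1}$. If equality holds, the intersections are exact, and so are the filtration steps for words of length $j+1$. This proves the claim.

Now suppose that the components of size $n$ satisfy a non-trivial linear relation. Assign to each product the sum of the sequences $I$ of its factors. Among the products in the relation, consider those for which this sum is largest, and choose one of them, $e_{\gamma_1,r_1}*\dots*e_{\gamma_s,r_s}$, with the fewest factors. Let
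\[
E=\bigoplus_i(\gamma_i,\mu_i),
\]
where $\mu_i\in\GL_{r_i}(\F_q)$ has irreducible characteristic polynomial. All structure constants in \eqref{eq:hall} are non-negative, so $[E]$ has a positive coefficient in the chosen product.

Suppose that $[E]$ occurs in a product $e_{\gamma'_1,r'_1}*\dots*e_{\gamma'_{s'},r'_{s'}}$ of the relation. Then $E$ has a filtration with quotients $(\gamma'_j,\mu'_j)$. By maximality, equality holds in \eqref{eq:lex} at each stage. So, for every $\gamma$, the monodromy of $E$ on $\gamma$ has an invariant filtration whose quotients have the ranks $r'_j$ with $\gamma'_j=\gamma$. Since the $\mu_i$ are irreducible, $s'\le s$. By minimality $s'=s$, and the Jordan-H\"older theorem shows that the two multisets agree. Thus $[E]$ occurs in exactly one term of the relation, which is a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{t:main}. In the corollaries, $\Sigma$ is as in the theorem.

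\begin{corollary}\label{c:indep}
Let $z=v-v^{-1}$, where $v\in\C^\times$ is not a root of unity. The algebras obtained from $\Sk(\Sigma)$ by specializing $a$ to non-zero complex numbers are all isomorphic.
\end{corollary}

\begin{proof}
Lemmas~\ref{l:disk}, \ref{l:lattice}, and \ref{l:balanced} do not involve $\F_q$. They show that every specialization is isomorphic to $S$.
\end{proof}

The \textbf{quantized $\GL_N$ character variety} of $\Sigma$ is the skein algebra of $\Sigma$ for the ribbon category of finite dimensional representations of quantum $\GL_N$; see \cite{BBJ,Co}.

\begin{corollary}\label{c:GLN}
For every $N\ge1$, the algebra $\Sph(\Sigma)$ surjects onto the quantized $\GL_N$ character variety of $\Sigma$ with parameter $v=q^{1/2}$.
\end{corollary}

\begin{proof}
Theorem~\ref{t:main} identifies $\Sph(\Sigma)$ with the specialization of $\Sk(\Sigma)$ at $a=v^{-N}$. Coloring links by the vector representation $V$ maps this algebra to the quantized character variety. Every irreducible representation is a summand of a tensor product of copies of $V$ and $V^*$, and tangles span the morphisms between such products \cite{KM,Bru}. So the map is onto.
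\end{proof}

For an oriented link $L\subset\Sigma\times I$ with a diagram $D$ on $\Sigma$ of writhe $\mathrm{wr}(D)$, put
\[
P(L)=a^{\mathrm{wr}(D)}\Psi(D)\in\Sph(\Sigma)\otimes\C[a^{\pm1}].
\]
This is an invariant of the smooth unframed link. For a Legendrian link, $tb$ is the writhe of a diagram whose blackboard framing is the contact framing.

\begin{corollary}\label{c:tb}
Let $\Lambda\subset\Sigma\times I$ be a Legendrian link with plat front $T$. Then
\[
tb(\Lambda)\le\operatorname{ord}_aP(\Lambda),
\]
and equality holds if and only if $T$ has an MCS over $\F_q$. The coefficient of $a^{tb(\Lambda)}$ in $P(\Lambda)$ is the count of MCSs in \eqref{eq:nu}. In particular, the set of objects of the Fukaya category that underlie MCSs of $\Lambda$ depends only on $tb(\Lambda)$ and the smooth isotopy class of $\Lambda$.
\end{corollary}

\begin{proof}
We have $P(\Lambda)=a^{tb(\Lambda)}\Psi\langle T\rangle$, so the inequality and the formula for the coefficient follow from Theorem~\ref{t:main}. By \eqref{eq:K}, each MCS contributes to \eqref{eq:nu} a positive multiple of the minimal object that it represents. No cancellation can occur, and the remaining statements follow.
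\end{proof}

\end{document}
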